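\documentclass[a4paper,11pt]{article}
\usepackage[a4paper,hmargin=2.8cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diam}{diam}
\newcommand{\TO}{\mathbf T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\fR}{\mathfrak R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Scaling limit of interacting and disordered edge modes\\ in Haldane-like models}
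\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the edge of a $2d$ topological insulator with one chiral mode, such as the Haldane model, when weak many-body interactions and weak disorder are present together. The disorder may be random, quasi-periodic with any frequency, or without any statistical regularity. We construct the ground state and prove that, for every configuration of the disorder, its correlation functions are asymptotic to those of a free chiral fermion in $1+1$ dimensions. The perturbation survives only in local amplitudes and in a bi-Lipschitz change of the coordinate along the edge. We then compute the Kubo response at large scales, for any ratio between frequency and wave number. The edge conductance is quantized; for ergodic disorder the edge susceptibility is determined by a non-random velocity. The proof is a convergent renormalization group analysis that uses neither translation invariance nor counterterms.
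\end{abstract}

\tableofcontents

\section{Introduction}

A two-dimensional insulator with nonzero Hall conductivity carries gapless modes along its boundary \cite{Halp}. Without many-body interactions, the equality between the conductance of these modes and the bulk Hall conductivity is a theorem, also for disordered samples \cite{SKR,EG,EGS}. The effective theory of Wen and of Fr\"ohlich and Kerler \cite{Wen,FK} predicts much more: at low energy the edge should be a chiral conformal field theory, whatever the microscopic interactions and impurities. For a single integer mode the heuristic reasons are simple. There is no state to backscatter into, so an impurity only shifts the phase of the electron \cite{KF}, and the Pauli principle forbids a contact interaction. One therefore expects the edge to behave as one free chiral fermion.

For lattice models, this picture has been justified when one of the two perturbations is absent. Antinucci, Mastropietro and Porta \cite{AMP}, and Mastropietro and Porta \cite{MP}, determined the scaling limit and the transport coefficients of weakly interacting edges that are translation invariant. Caragiulo, Mastropietro and Porta \cite{CMP} did so for a non-interacting edge with one mode, in a weak analytic quasi-periodic potential with Diophantine frequency. They leave open the interacting quasi-periodic edge and, more generally, the construction of a renormalization group (RG) for the scaling limit of systems that are both interacting and disordered. General identities between bulk and edge quantities of interacting fermions, such as the one of \cite{LMTW} at positive temperature, do not address the scaling limit.

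The difficulty is that the usual fermionic RG is organized around the Fermi momentum. The relevant terms are finitely many constants, and they are controlled by counterterms. A Diophantine condition preserves this structure, because it suppresses the processes that almost conserve momentum; see \cite{CMP}, and \cite{M} for an interacting chain. A random potential has Fourier components of comparable size at all small momenta. The relevant and marginal couplings then become functions of the position, and the interaction generates new ones at every scale.

In this paper we solve the problem for edges with one chiral mode, the class considered in \cite{CMP}. We work on the half-plane, and we add to the free Hamiltonian an arbitrary sum of small, finite-range, charge-conserving terms. No relation is assumed between the terms at different points. This covers the interacting Haldane model with an Anderson potential, with random hoppings or random interactions, and with quasi-periodic potentials of any frequency.

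Our first result is the construction of the ground state, together with the asymptotics of its correlation functions of any order. At large distances, each local operator of charge $0$ or $\pm1$ can be replaced by a multiple of $:\!\psi^+\psi^-\!:$ or of $\psi^\pm$, where $\psi^\pm$ is a free chiral fermion. The fermion is evaluated at $x_0-iT(x_1)$, where $T(x_1)$ is the time that a low-energy excitation needs to travel from $0$ to $x_1$. The error is smaller than the main term by a power of the distance, uniformly in the disorder. To our knowledge, this is the first construction of the scaling limit of a gapless ground state of lattice fermions with generic interactions and quenched random disorder.

Our second result is the computation of the Kubo response of the edge density and of the edge current to a slowly varying potential. It is an explicit functional of $T$. In the static limit the conductance is quantized for every configuration of the disorder. If the disorder is ergodic, $T(x)/x$ converges to a non-random inverse velocity $1/v$, and the susceptibility is $1/(2\pi v)$.

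The main new ingredient is a class of inhomogeneous chiral propagators on the lattice that is stable under two operations: the insertion of an arbitrary small, quasi-local self-energy, and decimation. In both cases the result is again in the class, up to a local change of the field and a short-range remainder. The first property is proved by an operator analogue of the Weierstrass preparation theorem. It allows us to remove the \emph{whole} quadratic part of the effective potential at each scale, and what is left contracts.

Several ideas come from earlier work. The elimination of redundant couplings by a change of the field goes back to Wegner \cite{Weg}. The travel-time coordinate is familiar from conformal field theories with a prescribed inhomogeneous velocity \cite{LM}. Our lattice propagator is an inhomogeneous variant of Stacey's \cite{St}. Quartic terms are irrelevant by antisymmetry, as in non-integrable Ising models \cite{GGM}. We treat the RG step as a map between Banach spaces, as in \cite{GMR}. Finally, we fix amplitudes by lattice Ward identities, following \cite{AMP,MP,CMP}.

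We do not treat edges with several modes. In that case there are marginal quartic couplings that depend on the position, and the analysis of the disordered fixed points of \cite{KFP,KF} remains open. Also, we take the Kubo formula as our definition of the response.

In Section \ref{sec:model} we define the model, and in Section \ref{sec:main} we state the results. Section \ref{sec:RG} contains the RG analysis and the proof of Theorem \ref{thm:corr}. In Section \ref{sec:transport} we prove Theorem \ref{thm:resp}. Two estimates of a standard kind are proved in the appendices.

\section{The model}\label{sec:model}

\subsection{The Hamiltonian and the Gibbs state}

Let $\Lambda=\ZZ\times\{0,1,2,\dots\}$, with points $\vec x=(x_1,x_2)$. We write $|\cdot|$ for the $\ell^1$ norm of a vector. Let $a_{\vec x,\sigma},a^*_{\vec x,\sigma}$, $\sigma=1,\dots,S$, be fermionic annihilation and creation operators, and let $n_{\vec x}=\sum_\sigma a^*_{\vec x,\sigma}a_{\vec x,\sigma}$. An operator $O$ is \emph{located at $\vec x$ with radius $r$} if it is a polynomial in the $a_{\vec y,\sigma},a^*_{\vec y,\sigma}$ with $|\vec y-\vec x|\le r$. It has \emph{charge} $q$ if $\sum_{\vec y}[n_{\vec y},O]=qO$. The Hamiltonian is, omitting the internal indices:
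\begin{equation}\label{eq:Ham}
\cH=\sum_{\vec x,\vec y\in\Lambda}a^*_{\vec x}H(\vec x,\vec y)a_{\vec y}+\sum_{\vec x\in\Lambda}\Phi_{\vec x}\;.
\end{equation}
The chemical potential is included in $H$, so that the Fermi level is zero.

\begin{assumption}[On the free Hamiltonian]\label{ass:1}
$H$ is a bounded self-adjoint operator on $\ell^2(\Lambda;\mathbb C^S)$. It commutes with the translations in $x_1$, and $H(\vec x,\vec y)=0$ for $|\vec x-\vec y|>r$.
\end{assumption}

We denote by $\hat H(k)$ the operator with kernel $\sum_{x_1}e^{-ikx_1}H((x_1,x_2),(0,y_2))$.

\begin{assumption}[On the spectrum of $H$]\label{ass:2}
There is $k_F\in\RR/2\pi\ZZ$ such that $\hat H(k)$ is invertible for all real $k\neq k_F$, and $0$ is a simple isolated eigenvalue of $\hat H(k_F)$. The corresponding eigenvalue branch $\varepsilon(k)$ satisfies $v_0:=\varepsilon'(k_F)>0$.
\end{assumption}

We call $\xi_\sigma(k;x_2)$ the normalized eigenfunction. The case $v_0<0$ follows by a reflection. Assumption \ref{ass:2} says that the Fermi level lies in a bulk gap and is crossed by one edge mode. The standard example is the Haldane model in its topological phase \cite{Hal}; see also \cite[Section 2]{AMP}.

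\begin{assumption}[On the perturbation]\label{ass:3}
Each $\Phi_{\vec x}$ is self-adjoint, has charge $0$, is located at $\vec x$ with radius $r$, and satisfies $\|\Phi_{\vec x}\|\le\lambda$.
\end{assumption}

\begin{remark}\label{rem:erg}
An example is $\Phi_{\vec x}=\varphi(\vec x)n_{\vec x}+\sum_{|\vec y-\vec x|\le r}w(\vec x,\vec y)n_{\vec x}n_{\vec y}$, with any small real functions $\varphi$ and $w$. We say that the perturbation is \emph{ergodic} if $\Phi$ is random, with a law that is invariant and ergodic under translations in $x_1$. We say that it is \emph{quasi-periodic} if each $\Phi_{\vec x}$ is a continuous function of a phase in a torus, and translating $\Phi$ in $x_1$ amounts to rotating the phase.
\end{remark}

For $\beta<\infty$ and a finite set $X\subset\Lambda$, let $\langle\cdot\rangle_{\beta,X}$ be the Gibbs (KMS) state of \eqref{eq:Ham} with the second sum restricted to $X$. It is a bounded perturbation of the quasi-free state on the half-plane \cite[Section 5.4.1]{BR}. Let $O(x_0)=e^{x_0\cH}Oe^{-x_0\cH}$ denote the imaginary-time evolution generated by the same Hamiltonian, and let $\TO$ be the fermionic time ordering. We are interested in:
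\begin{equation}\label{eq:limit}
\big\langle\TO\,O_1(x_{1,0})\cdots O_m(x_{m,0})\big\rangle:=\lim_{\beta\to\infty,\;X\uparrow\Lambda}\big\langle\TO\,O_1(x_{1,0})\cdots O_m(x_{m,0})\big\rangle_{\beta,X}\;.
\end{equation}
Operators at equal times are multiplied in the order in which they are written. We set $\bm x=(x_0,x_1)$.

\subsection{Transport}

Write $\cH=\sum_{\vec x}\cH_{\vec x}$, with $\cH_{\vec x}=\frac12\sum_{\vec y}(a^*_{\vec x}H(\vec x,\vec y)a_{\vec y}+\text{h.c.})+\Phi_{\vec x}$. For a finitely supported function $f$, let $n(f)=\sum_{\vec x}f(\vec x)n_{\vec x}$. Since $\cH_{\vec x}$ has charge $0$, we have the continuity equation:
\begin{equation}\label{eq:cont}
[\cH,n(f)]=\sum_{\vec x,\vec y}\big(f(\vec y)-f(\vec x)\big)[\cH_{\vec x},n_{\vec y}]\;.
\end{equation}
Accordingly, the density and the current along the edge are:
\begin{equation}
j_{0,\vec x}:=n_{\vec x}\;,\qquad j_{1,\vec x}:=i\sum_{\vec y}(y_1-x_1)[\cH_{\vec x},n_{\vec y}]\;.
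\end{equation}
Let $\mu,\phi\in C_c^\infty(\RR^2)$ be real. As in \cite{CMP}, we perturb the Hamiltonian by $-e^{\eta t}\mathcal P$ for $t\le0$, and we measure $\mathcal J_\nu$ in a strip of width $\ell$:
\begin{equation}
\mathcal P=\sum_{\vec x}\mu(\theta\vec x)\,n_{\vec x}\;,\qquad
\mathcal J_\nu=\theta\sum_{\vec y}\phi(\theta y_1,y_2/\ell)\,j_{\nu,\vec y}\;.
\end{equation}
The Kubo formula for the response in the state \eqref{eq:limit} is:
\begin{equation}\label{eq:kubo}
\chi_\nu(\eta,\theta,\ell)=i\int_{-\infty}^0dt\,e^{\eta t}\big\langle\big[\mathcal J_\nu,e^{i\cH t}\mathcal Pe^{-i\cH t}\big]\big\rangle\;,\qquad\nu=0,1.
\end{equation}

\section{Main result}\label{sec:main}

Let $\langle\cdot\rangle_{\rm ch}$ denote the correlations of the free chiral fermion on $\mathbb C$. They are defined by the fermionic Wick rule and by:
\begin{equation}
\langle\psi^-(z)\psi^+(w)\rangle_{\rm ch}=\frac1{2\pi(z-w)}\;.
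\end{equation}
Let $\Psi_{\pm1}=\psi^\pm$ and $\Psi_0={:\!\psi^+\psi^-\!:}$, where the colons exclude self-contractions. The scaling dimensions are $\Delta_{\pm1}=1/2$ and $\Delta_0=1$.

\begin{theorem}[Correlation functions]\label{thm:corr}
Under Assumptions \ref{ass:1}--\ref{ass:3}, there is $\lambda_0>0$, depending only on $H$ and $r$, such that the following holds for $\lambda\le\lambda_0$. The limit \eqref{eq:limit} exists for all local operators. There are a Lipschitz function $T:\RR\to\RR$ with $T(0)=0$ and, for each $q\in\{0,\pm1\}$, a linear functional $Z$ on the local operators of charge $q$, with $Z(O^*)=\overline{Z(O)}$ and:
\begin{equation}\label{eq:TZ}
|v_0T'-1|\le C\lambda\;,\qquad|Z(O)|\le C\|O\|e^{-cx_2}\;,\qquad
\Big||Z(a_{\vec x,\sigma})|-\frac{|\xi_\sigma(k_F;x_2)|}{\sqrt{v_0}}\Big|\le C\lambda
\end{equation}
for $O$ located at $\vec x$, which describe the correlations in the following sense.

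Let $m\ge2$, and let $O_i$ be operators located at $\vec x_i$, with charges $q_i\in\{0,\pm1\}$ and $\|O_i\|\le1$. Set:
\begin{gather*}
S_m=\Big\langle\TO\prod_{i=1}^m\big(O_i(x_{i,0})-\langle O_i\rangle\big)\Big\rangle\;,\qquad z_i=x_{i,0}-iT(x_{i,1})\;,\qquad\Delta=\sum_i\Delta_{q_i}\;,\\
R=\min_{i\ne j}|\bm x_i-\bm x_j|\;,\qquad R_*=\min_{i\neq j}\big(|\bm x_i-\bm x_j|+|x_{i,2}-x_{j,2}|\big)\;.
\end{gather*}
Then:
\begin{equation}\label{eq:apriori}
|S_m|\le Ce^{-c\sum_ix_{i,2}}+Ce^{-c\sqrt{R_*}}\;.
\end{equation}
If moreover $R\ge1$ and $\max_{i,j}|\bm x_i-\bm x_j|\le K_0R$, then:
\begin{equation}\label{eq:main}
\Big|S_m-\prod_{i=1}^mZ(O_i)\,\Big\langle\prod_{i=1}^m\Psi_{q_i}(z_i)\Big\rangle_{\rm ch}\Big|
\le\frac{Ce^{-c\sum_ix_{i,2}}}{R^{\Delta+\frac1{2\Delta+5}}}+Ce^{-c\sqrt{R_*}}\;.
\end{equation}
The constants $C,c>0$ depend only on $H$, $r$, $m$, $K_0$ and the radii of the operators.
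\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] For the two-point function, Eq.~\eqref{eq:main} gives:
\[
\big\langle\TO\,a_{\vec x,\sigma}(x_0)a^*_{\vec y,\sigma'}(y_0)\big\rangle
=\frac{Z(a_{\vec x,\sigma})\overline{Z(a_{\vec y,\sigma'})}}{2\pi\big(x_0-y_0-i(T(x_1)-T(y_1))\big)}+O\big(|\bm x-\bm y|^{-8/7}\big)\;.
\]
By \eqref{eq:TZ}, the amplitude is bounded away from zero on some row near the edge. Hence there is neither localization nor an anomalous exponent. We have not optimized the exponent of the error.
\item[(ii)] The theorem concerns each fixed $\Phi$; no average is taken and no configuration is excluded. The phase of $Z(a_{\vec x,\sigma})$ contains $e^{ik_Fx_1}$ and the accumulated forward scattering.
\item[(iii)] In the non-interacting Diophantine case, on a cylinder, \cite{CMP} obtains in addition that $T$ can be taken linear and that the amplitudes are quasi-periodic.
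\end{itemize}
\end{remark}

To state the second result, let $T_\theta(x)=\theta T(x/\theta)$, and let $w_{0,\theta}=T_\theta'$, $w_{1,\theta}=1$. Suppose that $\langle\mu,\phi\rangle_{\rm edge}:=\int dx\,\mu(x,0)\phi(x,0)\ne0$. The edge susceptibility $G_0$ and the edge conductance $G_1$ are:
\begin{equation}
G_\nu:=\lim_{\ell\to\infty,\;\theta\ell\to0}\ \lim_{\eta\to0^+}\frac{\chi_\nu(\eta,\theta,\ell)}{\langle\mu,\phi\rangle_{\rm edge}}\;.
\end{equation}

\begin{theorem}[Transport coefficients]\label{thm:resp}
Under the assumptions of Theorem \ref{thm:corr}, as $\ell\to\infty$ and $\theta\ell\to0$, uniformly in $\eta>0$:
\begin{equation}\label{eq:resp}
\chi_\nu(\eta,\theta,\ell)=\frac1{2\pi}\int dy\,w_{\nu,\theta}(y)\phi(y,0)\int_{-\infty}^ydx\,\partial_1\mu(x,0)\,e^{-\frac\eta\theta(T_\theta(y)-T_\theta(x))}+o(1)\;.
\end{equation}
In particular, for every $\Phi$:
\begin{equation}
G_1=\frac1{2\pi}\;.
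\end{equation}
If the perturbation is ergodic, there is a non-random $v=v_0+O(\lambda)$ such that, almost surely:
\begin{equation}\label{eq:homog}
\lim_{|x|\to\infty}\frac{T(x)}x=\frac1v\;,\qquad G_0=\frac1{2\pi v}\;.
\end{equation}
If the perturbation is quasi-periodic, \eqref{eq:homog} holds for every frequency and every phase, with $v$ constant on the closure of the orbit of the phase.
\end{theorem}

\subsection{Sketch of the proof}

After the integration of the bulk modes we are left with a Grassmann field on $\RR\times\ZZ$. At frequency $\omega$ its propagator is:
\[
g_\omega(x,y)=\frac i2\big(\sgn(x-y)+\sgn\omega\big)\frac{u_x(\omega)}{u_y(\omega)}\;,\qquad u_x(\omega)\simeq e^{-\omega T(x)}\;.
\]
This describes a particle that moves in one direction and picks up a factor at each site. The effective potential is small and quasi-local, and it has no symmetry in $x$.

Let $K$ be its quadratic part. The series for the dressed propagator $g(1-Kg)^{-1}$ is useless at small $\omega$, because the norm of $g_\omega$ is of order $1/|\omega|$. We prove instead that $g(1-Kg)^{-1}=\zeta\tilde g\zeta+Y$. Here $\zeta$ is diagonal, $Y$ is short-ranged, and $\tilde g$ has the same form as $g$, with a new function $\tilde u$. Self-adjointness of $\cH$ forces $|\tilde u_x(0)|=1$. The relevant part of $K$ is thus a phase, which we gauge away, and the marginal part is a correction to $T$.

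We then integrate out the frequencies $|\omega|\gtrsim1/\gamma$, and we express the remaining field by interpolation from the sublattice $\gamma\ZZ$. After rescaling, we are back to a model of the same kind. A term of degree $m$ has been multiplied by $\gamma^{2-m/2}$, and the quartic term gains a further $\gamma^{-1}$ because the field has one component. The effective potential therefore tends to zero geometrically, and the corrections to $T$ are summable. The same map, applied to observables, gives Theorem \ref{thm:corr}.

For Theorem \ref{thm:resp} we need the amplitudes $Z(n_{\vec x})$ and $Z(j_{1,\vec x})$. They fluctuate from site to site, but the vertex Ward identity shows that their local averages are $T'$ and $1$. A second Ward identity controls the short-time part of the Kubo integral.

\section{Renormalization group analysis}\label{sec:RG}

The construction involves an integer $L$, a decay rate $\kappa\le1/16$, an integer scale factor $\gamma$ and the threshold $\lambda_0$, which are chosen in this order. Constants $C,c$ do not depend on $\gamma$, $\beta$, $\Phi$ or the scale, while $C_\gamma$ may depend on $\gamma$. We take $\gamma$ so large that $C\gamma^{-1/2}\le1/2$ for finitely many constants $C=C(\kappa)$ that appear below.

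\subsection{Grassmann representation}

Let $\beta\in(0,\infty]$. Times belong to $[-\beta/2,\beta/2)$, fields are antiperiodic, and time differences are measured on the circle. A \emph{symbol} $\Gamma_\omega$ is a matrix in the space indices, depending on a frequency. Its kernel is $\beta^{-1}\sum_\omega e^{-i\omega(x_0-y_0)}\Gamma_\omega$, with $\omega\in\frac{2\pi}\beta(\ZZ+\frac12)$. For $\beta=\infty$ the normalized sum is replaced by $\int\frac{d\omega}{2\pi}$.

We write $\PP_\Gamma$ for the Gaussian Grassmann integral with $\PP_\Gamma(\psi^-_{\bm x}\psi^+_{\bm y})=\Gamma(\bm x,\bm y)$. We write $\EE_\Gamma F(\psi)=\PP_\Gamma(F(\psi+\cdot))$ for the associated convolution, and $\EE^{\rm T}_\Gamma$ for its cumulants.

Given a local operator $O$, we also denote by $O(x_0)$ the Grassmann polynomial obtained from its normal-ordered form by replacing $a^*,a$ with $\psi^+,\psi^-$ at time $x_0$. The Dyson expansion and the Wick rule give, for distinct times or disjoint supports:
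\begin{equation}\label{eq:grass}
\Big\langle\TO\prod_iO_i(x_{i,0})\Big\rangle_{\beta,X}=\frac{\PP_G\big(e^{V}\prod_iO_i(x_{i,0})\big)}{\PP_G(e^{V})}\;,\qquad V=-\int dx_0\sum_{\vec x\in X}\Phi_{\vec x}(x_0)\;.
\end{equation}
Here $G_\omega=(H-i\omega)^{-1}$, and the kernel at equal times is the limit $x_0-y_0\to0^-$. Overlapping operators at equal times are first multiplied into a single one.

\paragraph{Norms.} We consider functionals
\[
F=\sum_{m\ge0}\int F_m(d\bm x_1\cdots d\bm x_m)\,\psi_{\bm x_1}\cdots\psi_{\bm x_m}\;,
\]
where the $F_m$ are antisymmetric complex measures and all discrete labels are included in the integration. We also write $F_m$ for the term of degree $m$, and we set $F^\circ=F-F_0$. A \emph{cell} $\square$ is the product of a site and of the set of times in $[k,k+1)$, $k\in\ZZ$. Given a metric $d$ and a finite set of points $A$, called the anchor, let:
\begin{equation}
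\|F\|_{h,A}=\sum_{m\ge0}h^m\!\int|F_m|\,e^{\max_id(\bm x_i,A)}\;,\qquad
\tn V_h=\sum_{m\ge1}h^m\sup_\square\int_{\bm x_1\in\square}\!|V_m|\,e^{\max_{i,j}d(\bm x_i,\bm x_j)}\;.
\end{equation}
The first norm is used for observables. It satisfies $\|FF'\|_{h,A\cup A'}\le\|F\|_{h,A}\|F'\|_{h,A'}$, and $\|F\|_h$ denotes its version without weight. The second is used for potentials, which are taken modulo constants. A potential is \emph{summable} if $\|V\|_h<\infty$.

A covariance $\Gamma$ has \emph{determinant bound} $b$ if $|\det[\langle p_i,p'_j\rangle\Gamma(\bm x_i,\bm y_j)]_{i,j\le k}|\le b^{2k}$ for all $k$, all points, and all vectors $p_i,p'_j$ in the unit ball of a Hilbert space. By the Laplace expansion, determinant bounds add when covariances are added. The \emph{decay constant} of $\Gamma$ is:
\[
\alpha=\sup_{\bm x}\sum_\square\sup_{\bm y\in\square}\big(|\Gamma(\bm x,\bm y)|+|\Gamma(\bm y,\bm x)|\big)e^{d(\bm x,\bm y)}\;.
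\]
The next lemma is the usual fermionic cluster expansion, in our norms. It is proved in Appendix \ref{app:tree}.

\begin{lemma}\label{lem:tree}
Let $V$ be even, with $\epsilon:=8\alpha b^{-2}\tn V_{3b}\le1/2$. Define, with $n$ copies of $V$ in each cumulant:
\[
W=\sum_{n\ge1}\frac1{n!}\EE^{\rm T}_\Gamma(V;\dots;V)\;,\qquad\cE F=\sum_{n\ge0}\frac1{n!}\EE^{\rm T}_\Gamma(F;V;\dots;V)\;.
\]
\begin{itemize}
\item[(i)] $\EE_\Gamma$ is a contraction from $h=2b$ to $h=b$, for each of the above norms and for any metric.
\item[(ii)] $\tn{W-\EE_\Gamma V}_b\le\epsilon\tn V_{3b}$ and $\|\cE F-\EE_\Gamma F\|_{b,A}\le2\epsilon\|F^\circ\|_{3b,A}$. The second bound also holds without weights.
\item[(iii)] $\|\cE(FF')-\cE F\,\cE F'\|_b\le16\alpha b^{-2}e^{-d(A,A')}\|F\|_{3b,A}\|F'\|_{3b,A'}$.
\item[(iv)] If $\|V\|_{3b}<\infty$, then $\|W\|_b<\infty$ and $\EE_\Gamma(e^VF)=\mathsf z\,e^W\cE F$, with $\mathsf z\neq0$ independent of $F$.
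\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:gram}
Let $\Gamma_\omega$, $\omega\ne0$, be bounded operators on $\ell^2$ that vanish for $|\omega|>2$. If the rows and the columns of $\Gamma_\omega$ have $\ell^2$ norms at most $A_0|\omega|^{-1/2}$, then $\Gamma$ has determinant bound $C\sqrt{A_0}$, uniformly in $\beta$.
\end{lemma}

\begin{proof}
By polar decomposition, $\Gamma_\omega(x,y)$ is the scalar product of two vectors. Their squared norms are $\langle\delta_x,|\Gamma_\omega^*|\delta_x\rangle\le\|\Gamma^*_\omega\delta_x\|$ and $\langle\delta_y,|\Gamma_\omega|\delta_y\rangle\le\|\Gamma_\omega\delta_y\|$. Take the direct sum over $\omega$, with factors $\beta^{-1/2}e^{i\omega x_0}$ and $\beta^{-1/2}e^{i\omega y_0}$. Since $\beta^{-1}\sum_{|\omega|\le2}|\omega|^{-1/2}\le C$, the claim follows from the Gram--Hadamard inequality.
\end{proof}

\paragraph{Symmetries.} Let $\Theta$ be the antilinear map that reverses the order of products and sends $\psi^\pm$ at time $x_0$ to $\psi^\mp$ at time $-x_0$. A potential is \emph{symmetric} if it has charge zero and is invariant under $\Theta$ and under time translations. The potential in \eqref{eq:grass} is symmetric because $\Phi_{\vec x}^*=\Phi_{\vec x}$. All our covariances satisfy $\Gamma_\omega^*=\Gamma_{-\omega}$, so that $\EE_\Gamma$ commutes with $\Theta$.

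A symbol $M_\omega$ defines the substitution $\psi^-\mapsto M\psi^-$. We extend it to $\psi^+$ by requiring that it commute with $\Theta$. If $\psi$ has covariance $g_\omega$, the substituted field has covariance $M_\omega g_\omega M_{-\omega}^*$.

\paragraph{Regularity in the frequency.} For a smooth function on $I\subset\RR$, let:
\begin{equation}
[f]_{a,I}=\sup_{\omega\in I}\sum_{k\ge0}\frac{a^k}{k!^2}|\partial^kf(\omega)|\;.
\end{equation}
We omit $I$ if it is the whole domain of $f$. By the Leibniz rule, the sum is submultiplicative at each $\omega$. From $\frac12e^{\sqrt t}\le\sum_kt^k/k!^2\le e^{2\sqrt t}$, and from integration by parts, we get:
\begin{equation}\label{eq:gevrey}
\Big[\int dt\,e^{i\omega t}\check f(t)\Big]_{a}\le\int dt\,e^{2\sqrt{a|t|}}|\check f(t)|\;,\qquad
\Big|\int\frac{d\omega}{2\pi}e^{-i\omega t}f(\omega)\Big|\le2[f]_a\,e^{-\sqrt{a|t|}}\;,
\end{equation}
the second for $f$ supported in $[-3,3]$. By Poisson summation, a kernel at $1\le\beta<\infty$ is the antiperiodization of the kernel at $\beta=\infty$. It satisfies the same decay bound, with a constant depending on $a$.

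We fix even cutoff functions $0\le\varrho,\tilde\varrho\le1$ of Gevrey class $3/2$, so that $[\varrho]_a$ and $[\tilde\varrho]_a$ are finite for all $a$. The function $\varrho$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. The function $\tilde\varrho$ equals $1$ on $[-2,2]$ and is supported in $[-3,3]$.

\paragraph{Chiral propagators.} Given functions $s=(s_x(\omega))_{x\in\ZZ}$, define $u_x$ by $u_0=1$ and $u_x=e^{-s_x}u_{x-1}$. Let, with $\sgn0=0$:
\begin{equation}\label{eq:g}
g^s_\omega(x,y)=\frac i2\big(\sgn(x-y)+\sgn\omega\big)\frac{u_x(\omega)}{u_y(\omega)}\;.
\end{equation}
Let $U$ be the weighted shift $(Uf)(x)=e^{-s_x}f(x-1)$. If $\operatorname{Re}s_x(\omega)/\omega\ge1/2$, then summing a geometric series in $U$ (for $\omega>0$) or in $U^{-1}$ (for $\omega<0$) gives:
\begin{equation}\label{eq:cayley}
g^s=\frac i2(1+U)(1-U)^{-1}\;,\qquad|g^s_\omega(x,y)|\le e^{-|\omega||x-y|/2}\;.
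\end{equation}
In particular, Lemma \ref{lem:gram} applies to $\varrho g^s$. All the covariances on $\ZZ$ that we use satisfy its hypothesis with an absolute constant $A_0$, and we fix a common determinant bound $b\ge1$ for them. For fields on $\ZZ$ we use, unless otherwise stated:
\begin{equation}
h=4b\;,\qquad d(\bm x,\bm y)=\sqrt{\kappa|x_0-y_0|}+\kappa|x_1-y_1|\;,
\end{equation}
and we drop $h$ from the notation.

\begin{definition}
A pair $(s,V)$ is \emph{admissible} if $V$ is a symmetric potential for a field on $\ZZ$, its kernels have densities, and the functions $s_x:[-2,2]\to\mathbb C$ satisfy:
\begin{equation}\label{eq:adm}
s_x(0)=0\;,\qquad s_x(-\omega)=-\overline{s_x(\omega)}\;,\qquad[\partial s_x-1]_\kappa\le1/4\;.
\end{equation}
\end{definition}

\subsection{Integration of the massive modes}\label{sec:massive}

Multiplying $\cH$ by a constant only rescales $\lambda$, the times, $T$ and $Z$. In this section and in the next two we can therefore choose the unit of energy so that $v_0=L$, a large integer.

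\begin{proposition}\label{prp:bulk}
For $L$ large, and then for $\kappa$ small, there is a decomposition
\begin{equation}\label{eq:Gdec}
G_\omega=\Gamma^{\rm b}_\omega+\varrho(\omega)M^{\rm b}_\omega g_\omega^{s^{(0)}}(M^{\rm b}_{-\omega})^*
\end{equation}
with the following properties, uniformly in $\beta\ge1$. The functions $s^{(0)}_x$ satisfy \eqref{eq:adm} with $1/8$ in place of $1/4$, and $\partial s_x^{(0)}(0)=1$. Both terms in \eqref{eq:Gdec} have finite determinant bounds, and:
\begin{equation}\label{eq:bulkbd}
\begin{split}
|\Gamma^{\rm b}(x_0,\vec x;y_0,\vec y)|&\le Ce^{-2d_{\rm b}}\;,\qquad d_{\rm b}:=\sqrt{\kappa|x_0-y_0|}+\kappa|\vec x-\vec y|/L\;,\\
|M^{\rm b}(x_0,\vec x;\bm y)|&\le Ce^{-2d((x_0,x_1/L),\bm y)}e^{-2\kappa x_2/L}\;.
\end{split}
\end{equation}
Finally, $\sum_yM^{\rm b}_{\omega=0}(\vec x,\sigma;y)=e^{ik_Fx_1}\xi_\sigma(k_F;x_2)/\sqrt{v_0}$.
\end{proposition}

The proof is in Appendix \ref{app:bulk}. Let $\cS_{\rm b}$ be the substitution defined by $M^{\rm b}$. We apply Lemma \ref{lem:tree} to $\Gamma^{\rm b}$, with the metric $d_{\rm b}$ and the potential in \eqref{eq:grass}. This potential is a polynomial of bounded degree, so its norm is at most $C\lambda$ for any fixed $h$. We can thus increase the determinant bound of $\Gamma^{\rm b}$ until it compensates the constants in \eqref{eq:bulkbd}. Define:
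\[
V^{(0)}=\cS_{\rm b}W\;,\qquad\fR_{\rm b}F=\cS_{\rm b}\cE F\;.
\]
These definitions make sense also for $\beta=\infty$ and $X=\Lambda$. The pair $(s^{(0)},V^{(0)})$ is admissible. For operators as in Theorem \ref{thm:corr}, and with the anchor $\bm a=(x_0,x_1/L)$:
\begin{equation}\label{eq:scale0}
\begin{gathered}
\tn{V^{(0)}}\le C\lambda\;,\qquad\|(\fR_{\rm b}O(x_0))^\circ\|_{\bm a}\le Ce^{-\kappa x_2/L}\;,\\
\Big\|\fR_{\rm b}\prod_iO_i(x_{i,0})-\prod_i\fR_{\rm b}O_i(x_{i,0})\Big\|\le Ce^{-c\sqrt{R_*}}\;.
\end{gathered}
\end{equation}
In the first bound, the decay of $M^{\rm b}$ in $x_2$ controls the sum over the depth of the pinned field. In the second, a field at depth $y_2$ carries a factor $e^{-\kappa|x_2-y_2|/L}$ from the weight and a factor $e^{-\kappa y_2/L}$ from $M^{\rm b}$. The third follows from $m-1$ applications of Lemma \ref{lem:tree}(iii).

For finite $\beta$ and $X$, the addition principle and Lemma \ref{lem:tree}(iv) give:
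\begin{equation}\label{eq:id0}
\frac{\PP_G(e^VF)}{\PP_G(e^V)}=\frac{\PP_{\varrho g^{s^{(0)}}}\big(e^{V^{(0)}}\fR_{\rm b}F\big)}{\PP_{\varrho g^{s^{(0)}}}\big(e^{V^{(0)}}\big)}\;.
\end{equation}

\subsection{The flow of the effective potentials}

Let $\beta\ge1$ and let $(s,V)$ be admissible. Suppose that $\delta:=\tn V$ is small, depending on $\gamma$; in particular $\delta\le1/\gamma$. We shall construct a new pair $(s',V')$ at inverse temperature $\beta/\gamma$. Set:
\[
g=g^s\;,\qquad a=4\kappa/\gamma\;,\qquad I_0=[-3/\gamma,3/\gamma]\;,\qquad I_1=\{1/\gamma\le|\omega|\le2\}\;.
\]

\subsubsection{The dressed propagator}

The symbols with finite norm
\begin{equation}
\|B\|_{I,\nu}=\sum_{j\in\ZZ}e^{\nu|j|}\sup_x\,[B(x,x-j)]_{a,I}
\end{equation}
form a Banach algebra. Write $V=V_2+V_{\ge4}$, with $V_2=\int d\bm x\,d\bm y\,\psi^+_{\bm x}K(x_0-y_0;x_1,y_1)\psi^-_{\bm y}$. For \emph{all} real $\omega$, also when $\beta<\infty$, define $K_\omega=\int_{-\beta/2}^{\beta/2}dt\,e^{i\omega t}K(t)$. The symmetry $\Theta V=V$ and the first of \eqref{eq:gevrey} imply:
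\begin{equation}
K_\omega^*=K_{-\omega}\;,\qquad\|K\|_{\RR,\kappa/2}\le C\delta\;.
\end{equation}
The next proposition is the central step of the proof.

\begin{proposition}[Factorization of the dressed propagator]\label{prp:dress}
For $0<|\omega|\le2$, the operator $g^K=g(1-\varrho Kg)^{-1}$ exists on $\ell^2(\ZZ)$. Moreover:
\begin{itemize}
\item[(i)] $\|g^K\|_{I_1,2\kappa/\gamma}\le C_\gamma$ and $\|g^K-g\|_{I_1,2\kappa/\gamma}\le C_\gamma\delta$.
\item[(ii)] There are functions $\tilde s_x,\zeta_x$ and a symbol $Y$, smooth on the whole of $I_0$, such that:
\begin{equation}\label{eq:fact}
g^K_\omega(x,y)=\zeta_x(\omega)\,g^{\tilde s}_\omega(x,y)\,\zeta_y(\omega)+Y_\omega(x,y)\qquad\text{for }\omega\in I_0\setminus\{0\}\;.
\end{equation}
They satisfy:
\begin{gather}
[\tilde s_x-s_x]_{a,I_0}+[\zeta_x-1]_{a,I_0}+\|Y\|_{I_0,\kappa/2}\le C\delta\;,\label{eq:factbd}\\
\tilde s_x(-\omega)=-\overline{\tilde s_x(\omega)}\;,\qquad\zeta_x(-\omega)=\overline{\zeta_x(\omega)}\;.\label{eq:factsym}
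\end{gather}
\end{itemize}
\end{proposition}

\begin{proof}
(i) For $1/\gamma\le\omega\le2$, Eq.~\eqref{eq:adm} gives $\operatorname{Re}s_x\ge3/(4\gamma)$ and $\sum_{k\ge1}a^k|\partial^ks_x|/k!^2\le5\kappa/\gamma$. By submultiplicativity at each $\omega$:
\[
\|U\|_{[1/\gamma,2],2\kappa/\gamma}\le e^{(-3/4+5\kappa+2\kappa)/\gamma}\le e^{-1/(4\gamma)}\;.
\]
The same holds for $U^{-1}$ at negative frequencies. Hence $\|g\|_{I_1,2\kappa/\gamma}\le C\gamma$, and (i) follows from the Neumann series.

(ii) On $I_0$ we have $\varrho=1$. Let $\nu=\kappa/2$, and write $\|\cdot\|$ for $\|\cdot\|_{I_0,\nu}$ in this proof. Since $[s_x]_{a,I_0}\le5/\gamma$, for $\gamma$ large we have $[e^{\pm s_x}]_{a,I_0}\le e^{\nu/4}$.

\emph{Step 1: division by $1-U$.} Let $B^{[j]}$ be the part of a symbol $B$ supported on the entries $(x,x-j)$. Then $B=\mathfrak r(B)+\mathfrak e(B)(1-U)$, where:
\[
\mathfrak r(B)=\sum_jB^{[j]}U^{-j}\;,\qquad
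\mathfrak e(B)=-\sum_{j>0}B^{[j]}\sum_{l=1}^{j}U^{-l}+\sum_{j<0}B^{[j]}\sum_{l=0}^{|j|-1}U^l\;.
\]
The remainder $\mathfrak r(B)$ is diagonal. Each factor $U^{\mp1}$ in these sums moves $B^{[j]}$ one step towards the main diagonal, so it multiplies the norm by at most $e^{-\nu/2}$. Therefore $\|\mathfrak r(B)\|+\|\mathfrak e(B)\|\le C\|B\|$. This uses only $[e^{\pm s_x}]_{a,I_0}\le e^{\nu/2}$. The mirror formulas give a division with $1-U$ on the left.

\emph{Step 2: preparation.} Let $B=\frac i2K(1+U)$. We look for a diagonal $\rho$ and a symbol $E$ such that:
\begin{equation}\label{eq:prep}
1-U-B=(1+E)(1-U-\rho)\;.
\end{equation}
This is equivalent to $\rho-E(1-U)=B-E\rho$. It is thus enough to solve:
\[
\rho=\mathfrak r(B-E\rho)\;,\qquad E=-\mathfrak e(B-E\rho)\;.
\]
As $\|B\|\le C\delta$, the contraction principle gives a solution with $\|\rho\|+\|E\|\le C\delta$. Let $U_1=(1-\rho)^{-1}U$, which is again a weighted shift, and let $N=(1-\rho)^{-1}(1+E)^{-1}$. Then \eqref{eq:prep} reads $1-U-B=N^{-1}(1-U_1)$. We have:
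\begin{equation}\label{eq:div}
\tfrac12(1+U)=d_1-\tfrac12(1-\rho)(1-U_1)\;,\qquad N=d_2+(1-U_1)E_1\;.
\end{equation}
The first identity holds with $d_1=1-\rho/2$. The second is obtained by dividing $N-1$ on the left; $d_2$ is diagonal and $\|d_2-1\|+\|E_1\|\le C\delta$. Define:
\begin{gather*}
\zeta=(d_1d_2)^{1/2}\;,\qquad\tilde U=(d_1/d_2)^{1/2}\,U_1\,(d_1/d_2)^{-1/2}\;,\\
Y=\tfrac i2d_1d_2+id_1E_1-\tfrac i2(1-\rho)N\;.
\end{gather*}
The shift $\tilde U$ has weights $e^{-\tilde s_x}$, with $\tilde s_x$ close to $s_x$, and \eqref{eq:factbd} holds.

\emph{Step 3: inversion on weighted spaces.} Let $\ell^2_\pm$ be the space with norm $\|e^{\mp\nu x}f\|_2$. For each $\omega\in I_0$, our symbols act boundedly on both spaces. The shifts $U,U_1,\tilde U$ are strict contractions on $\ell^2_+$, and their inverses are strict contractions on $\ell^2_-$. Thus the first of \eqref{eq:cayley} defines an operator $g^{s,\pm}$ on $\ell^2_\pm$. Its kernel is \eqref{eq:g} with $\pm1$ in place of $\sgn\omega$. On $\ell^2_\pm$ we compute, using \eqref{eq:div}:
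\begin{equation}\label{eq:gKpm}
\begin{split}
g^{K,\pm}:=g^{s,\pm}(1-Kg^{s,\pm})^{-1}&=\tfrac i2(1+U)(1-U-B)^{-1}\\
&=\tfrac i2(1+U)(1-U_1)^{-1}N=\zeta g^{\tilde s,\pm}\zeta+Y\;.
\end{split}
\end{equation}

\emph{Step 4: symmetry.} The symbol $Y$ is the same for both signs. Hence:
\[
D_\omega(x,y):=-i\big(g^{K,+}_\omega-g^{K,-}_\omega\big)(x,y)=\zeta_x\zeta_y\,\tilde u_x/\tilde u_y\;.
\]
By \eqref{eq:adm}, $(g^{s,+}_\omega)^*=g^{s,-}_{-\omega}$ as kernels. Since $K_\omega^*=K_{-\omega}$, the same relation holds for $g^{K,\pm}$, and so $D_\omega^*=D_{-\omega}$. On the diagonal this gives the second of \eqref{eq:factsym}, because $\zeta_x$ is close to $1$. The entry $(x,x-1)$ then gives the first, because $\tilde s_x$ is small.

\emph{Step 5: back to $\ell^2$.} By \eqref{eq:factsym}, $\tilde s_x(0)$ is purely imaginary. Also, $|\partial\tilde s_x-\partial s_x|\le C_\gamma\delta$. Therefore $\operatorname{Re}\tilde s_x(\omega)/\omega\ge1/2$, and the kernel \eqref{eq:gKpm} with $\pm=\sgn\omega$ defines a bounded operator $g^K$ on $\ell^2$. It satisfies $g^K=g+gKg^K=g+g^KKg$, since these identities hold for the kernels. Consequently $1+Kg^K$ is the inverse of $1-Kg$ on $\ell^2$, and \eqref{eq:fact} follows.
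\end{proof}

We note a consequence for later use. Since $|e^{-z}-e^{-z'}|\le|z-z'|$ in the right half-plane, items (i) and (ii) give:
\begin{equation}\label{eq:gKg}
|g^K_\omega(x,y)-g_\omega(x,y)|\le C_\gamma\delta\,(1+|x-y|)\qquad\text{for }0<|\omega|\le2\;.
\end{equation}

\subsubsection{Single-scale integration}

Since $\tilde s_x(0)$ is imaginary, we can write $\tilde u_x(\omega)=e^{i\varphi_x}w_x(\omega)$, where $w_x(0)=1$ and $\varphi_x$ is real, with $\varphi_0=0$ and $|\varphi_x-\varphi_{x-1}|\le C\delta$. Let $p_y(x)=\max(0,1-|x/\gamma-y|)$, so that $\sum_{y\in\ZZ}p_y=1$. Define:
\begin{equation}\label{eq:snew}
\begin{split}
s'_y(\omega)&=\sum_{\gamma(y-1)<x\le\gamma y}\big(\tilde s_x(\omega/\gamma)-\tilde s_x(0)\big)\;,\\
M_\omega(x,y)&=\tilde\varrho(\omega)\,e^{i\varphi_x}\,p_y(x)\,\zeta_x(\omega/\gamma)\,\frac{w_x(\omega/\gamma)}{w_{\gamma y}(\omega/\gamma)}\;.
\end{split}
\end{equation}
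Let $M(\bm x,\bm y)$ be the kernel of this symbol at inverse temperature $\beta/\gamma$, evaluated at the time difference $x_0/\gamma-y_0$. The rescaling map $\cS$ is the substitution:
\begin{equation}\label{eq:S}
\psi^-_{\bm x}\longmapsto\gamma^{-1/2}\int d\bm y\,M(\bm x,\bm y)\,\psi^-_{\bm y}\;.
\end{equation}
The function $u$ associated with $s'$ is $u'_y(\omega)=w_{\gamma y}(\omega/\gamma)$. Suppose that the field on the right of \eqref{eq:S} has covariance $\varrho g^{s'}$. Then, by \eqref{eq:factsym}, the whole right-hand side has covariance $\varrho(\gamma\omega)g^{\rm IR}_\omega$, where:
\[
g^{\rm IR}_\omega(x,y)=\frac i2\zeta_x\zeta_y\frac{\tilde u_x}{\tilde u_y}\Big(\sum_{x',y'}p_{x'}(x)p_{y'}(y)\sgn(x'-y')+\sgn\omega\Big)\;.
\]
We can therefore split $\varrho g^K=\varrho(\gamma\,\cdot)g^{\rm IR}+\Gamma$, with:
\begin{equation}\label{eq:Gamma}
\Gamma_\omega=\big(\varrho(\omega)-\varrho(\gamma\omega)\big)g^K_\omega+\varrho(\gamma\omega)\big(Y_\omega+\zeta g^{\tilde s}_\omega\zeta-g_\omega^{\rm IR}\big)\;.
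\end{equation}
In the difference $\zeta g^{\tilde s}\zeta-g^{\rm IR}$ the term $\sgn\omega$ cancels, so this symbol is smooth at $\omega=0$. Its entries are bounded by an absolute constant for $|\omega|\le2/\gamma$, and they vanish for $|x-y|\ge2\gamma$. Hence its rows and columns have $\ell^2$ norm at most $C\sqrt\gamma\le C|\omega|^{-1/2}$.

Together with \eqref{eq:cayley} and Proposition \ref{prp:dress}, this shows that, for $\delta$ small, $\varrho g^K$, $\Gamma$ and their difference satisfy the hypothesis of Lemma \ref{lem:gram} with an absolute constant, as announced. Furthermore, by \eqref{eq:gevrey}:
\begin{equation}
|\Gamma(\bm x,\bm y)|\le C_\gamma e^{-2d_\gamma(\bm x,\bm y)}\;,\qquad d_\gamma(\bm x,\bm y):=d(\bm x/\gamma,\bm y/\gamma)\le\gamma^{-1/2}d(\bm x,\bm y)\;.
\end{equation}
We apply Lemma \ref{lem:tree} to $\Gamma$ and $V_{\ge4}$, with the metric $d_\gamma$ and $\alpha\le C_\gamma$, and we define:
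\begin{equation}
V'=\cS W\;,\qquad\fR F=\cS\cE F\;.
\end{equation}

\begin{lemma}\label{lem:M}
For $\bm x,\bm x'$ in the old lattice and $\bm y$ in the new one:
\begin{align}
|M(\bm x,\bm y)|&\le Ce^{-2d(\bm x/\gamma,\bm y)}\;,\label{eq:M1}\\
|M(\bm x',\bm y)-M(\bm x,\bm y)|&\le C\gamma^{-1}|\bm x'-\bm x|\,e^{2d_\gamma(\bm x,\bm x')}e^{-2d(\bm x/\gamma,\bm y)}\;.\label{eq:M2}
\end{align}
If $\beta=\infty$, then $\int d\bm y\,M(\bm x,\bm y)=e^{i\varphi_{x_1}}(1+O(\delta))$.
\end{lemma}

For $\beta<\infty$, the times in \eqref{eq:M2} are represented at minimal distance from each other.

\begin{proof}
For $|x-\gamma y|\le\gamma+1$, the logarithm of the ratio in \eqref{eq:snew} is a sum of at most $\gamma+1$ terms. Each has norm $[\cdot]_{4\kappa,[-3,3]}$ at most $C/\gamma+C\delta\le C/\gamma$. Thus $[M(x,y)]_{4\kappa}\le C$, and \eqref{eq:M1} follows from \eqref{eq:gevrey}. Replacing $x$ by $x+1$ changes each factor of $M_\omega(x,y)$ by at most $C/\gamma$ in this norm. A derivative in $x_0$ multiplies the symbol by $-i\omega/\gamma$. Summing along a path from $\bm x$ to $\bm x'$ gives \eqref{eq:M2}. If $\beta/\gamma<1$ there is nothing to prove: no frequency lies in the support of $\tilde\varrho$, so the kernel vanishes. The last claim is $\sum_yM_0(x,y)=e^{i\varphi_x}\zeta_x(0)$.
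\end{proof}

\begin{proposition}[One step of the flow]\label{prp:step}
The potential $V'$ is symmetric, $s'$ satisfies the first two conditions in \eqref{eq:adm}, and the following holds.
\begin{itemize}
\item[(i)] $\tn{V'_{\ge4}}\le C\gamma^{-1}\tn{V_{\ge4}}+C_\gamma\tn{V_{\ge4}}^2$ and $\tn{V'_2}\le C_\gamma\tn{V_{\ge4}}$.
\item[(ii)] $\sup_y[\partial s'_y-1]_\kappa\le\sup_x[\partial s_x-1]_\kappa+C_\gamma\delta$ and $\sup|\partial^2s'|\le\gamma^{-1}\sup|\partial^2s|+C_\gamma\delta$.
\item[(iii)] $\|(\fR F)^\circ\|_{A/\gamma}\le\frac12\|F^\circ\|_A$, also without weights, and $|(\fR F)_0-F_0|\le2\|F^\circ\|$. Furthermore:
\begin{equation}\label{eq:factor}
\|\fR(FF')-\fR F\,\fR F'\|\le C_\gamma e^{-d_\gamma(A,A')}\|F\|_A\|F'\|_{A'}\;.
\end{equation}
\item[(iv)] If $\beta<\infty$ and $V$ is summable, then $V'$ is summable and
\[
\PP_{\varrho g^s}(e^VF)=\mathsf z\,\PP_{\varrho g^{s'}}(e^{V'}\fR F)\;,
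\]
with $\mathsf z\ne0$ independent of $F$.
\end{itemize}
\end{proposition}

\begin{proof}
The symmetries hold by construction and by \eqref{eq:factsym}.

(i) The diameter of the new points $\bm y_i$ is at most the $d_\gamma$-diameter of the old points $\bm x_i$, plus $\sum_id(\bm x_i/\gamma,\bm y_i)$. By \eqref{eq:M1}, each field then costs a factor $C\gamma^{-1/2}$, which includes the change of $h$ from $b$ to $4b$. When one new point is pinned in a cell, the sum over the cell of the corresponding old point costs $C\gamma^2$. So $\cS$ multiplies the norm of a term of degree $m$ by at most:
\begin{equation}\label{eq:power}
C\gamma^2(C\gamma^{-1/2})^m\;.
\end{equation}
By Lemma \ref{lem:tree}, this gives the bound on $V_2'$ and bounds the contribution of $W-\EE_\Gamma V_{\ge4}$ by $C_\gamma\tn{V_{\ge4}}^2$. It also gives the factor $C/\gamma$ for the terms of $\EE_\Gamma V_{\ge4}$ with $m\ge6$.

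We are left with the quartic part of $\EE_\Gamma V_{\ge4}$. By Lemma \ref{lem:tree}(i), its norm is at most $\tn{V_{\ge4}}$ for the \emph{original} metric $d$. Each monomial contains a product $\psi^-_{\bm x}\psi^-_{\bm x'}$, and by anticommutativity:
\[
\cS\psi^-_{\bm x}\;\cS\psi^-_{\bm x'}=\cS\psi^-_{\bm x}\,\big(\cS\psi^-_{\bm x'}-\cS\psi^-_{\bm x}\big)\;.
\]
We use \eqref{eq:M2} for the last factor. The growth in $|\bm x-\bm x'|$ is absorbed by the weight, because $d_\gamma\le\gamma^{-1/2}d$. This improves \eqref{eq:power} by a factor $C/\gamma$.

(ii) By \eqref{eq:snew}, $\partial s'_y(\omega)$ is the average of $(\partial\tilde s_x)(\omega/\gamma)$ over the block. The rescaling of the argument does not increase $[\cdot]_\kappa$. From $[\partial f]_\kappa\le(4\kappa)^{-1}[f]_{4\kappa}$ and \eqref{eq:factbd}, we get $[(\partial\tilde s_x-\partial s_x)(\cdot/\gamma)]_\kappa\le C_\gamma\delta$. Both claims follow.

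(iii) For observables no point is pinned, so that $\cS$ costs $(C\gamma^{-1/2})^m$ in degree $m$. The claims follow from Lemma \ref{lem:tree}(i)--(iii).

(iv) Only finitely many frequencies lie in the support of $\varrho$, and $K_\omega$ is trace class. For a polynomial $F$ and small $t$, the Wick rule gives:
\[
\PP_{\varrho g}(e^{tV_2}F)=\prod_\omega\det(1-t\varrho K_\omega g_\omega)\;\PP_{\varrho g(1-t\varrho Kg)^{-1}}(F)\;.
\]
The left-hand side is entire in $t$. The right-hand side is meromorphic, and by Proposition \ref{prp:dress} the inverse exists at $t=1$. So the identity holds at $t=1$, with a nonzero determinant. By the determinant bounds it extends to all functionals of finite norm. We apply it to $e^{V_{\ge4}}F$, and we conclude by \eqref{eq:Gamma}, the addition principle and Lemma \ref{lem:tree}(iv).
\end{proof}

\subsubsection{Iteration and thermodynamic limit}\label{sec:iter}

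Starting from $(s^{(0)},V^{(0)})$, we obtain pairs $(s^{(n)},V^{(n)})$ at inverse temperatures $\beta\gamma^{-n}$, and maps $\fR_n$ from scale $n$ to scale $n+1$. By \eqref{eq:scale0}, Proposition \ref{prp:step}(i)--(ii) and induction, for $\lambda$ small all these pairs are admissible, and:
\begin{equation}\label{eq:flow}
\delta_n:=\tn{V^{(n)}}\le C_\gamma\lambda\gamma^{-n/2}\;,\qquad\sup|\partial^2s^{(n)}|\le C_\gamma\gamma^{-n/2}\;.
\end{equation}
For $\beta<\infty$ the iteration stops at the first $n$ with $\beta\gamma^{-n}<1$, where the remaining field vanishes. For an observable $F$ on scale $n$, define:
\begin{equation}\label{eq:En}
\langle F\rangle_n=\lim_{j\to\infty}(\fR_{j}\cdots\fR_nF)_0\;.
\end{equation}
By Proposition \ref{prp:step}(iii) the convergence is geometric, $|\langle F\rangle_n|\le C\|F\|$, and $\langle F\rangle_n=\langle\fR_nF\rangle_{n+1}$. By \eqref{eq:id0} and Proposition \ref{prp:step}(iv), the correlation function \eqref{eq:grass} equals:
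\begin{equation}\label{eq:rep}
\Big\langle\fR_{\rm b}\prod_iO_i(x_{i,0})\Big\rangle_0\;.
\end{equation}

Consider now a sequence of data $(\beta,\Phi)$ such that $\beta\to\infty$ and each $\Phi_{\vec x}$ converges; the limit $X\uparrow\Lambda$ is a special case. We claim that, at each fixed scale, every $s^{(n)}_x$ converges, and that the kernels of $V^{(n)}$ and of the image of a fixed observable converge in total variation on bounded sets. The limits are the objects constructed from the limiting data at $\beta=\infty$.

This follows by induction on $n$. The entries of $K$ converge in $[\cdot]_a$, because $a<\kappa/4$ makes large times uniformly negligible in \eqref{eq:gevrey}. Products, divisions, power series and the fixed point iteration in Proposition \ref{prp:dress} are uniformly approximated by expressions that involve finitely many entries, thanks to the exponential weights. So $s'$, $\Gamma$ and $M$ converge entry by entry, and their kernels converge pointwise. In the expansion of Appendix \ref{app:tree}, three kinds of terms are uniformly small: those with many vertices, those with a vertex of large degree (because $4b>3b$), and those with a point far from the anchor or from the pinned cell. What remains is a finite sum of integrals of bounded, pointwise convergent functions against measures that converge in total variation. The same argument applies to the integration of the massive modes, which starts the induction.

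Since the limit \eqref{eq:En} is uniform in the data, the limit \eqref{eq:limit} exists and is given by \eqref{eq:rep} with $\beta=\infty$ and $X=\Lambda$. From now on we consider only this case.

\subsection{The correlation functions}

\subsubsection{The flow of a local operator}

Let $O$ be located at $\vec x$, with charge $q\in\{0,\pm1\}$ and $\|O\|\le1$. Its image on scale $n$ is:
\[
F^{(n)}=\fR_{n-1}\cdots\fR_0\fR_{\rm b}\big(O(x_0)-\langle O\rangle\big)\;,
\]
with anchor $\bm a_n=\gamma^{-n}(x_0,x_1/L)$. Let $\hat{\bm a}_n$ be the lattice point obtained by rounding the space coordinate of $\bm a_n$ towards zero. Let $\varphi^{(n)}$ be the phase $\varphi$ of the $n$-th step, evaluated at this point. It vanishes for large $n$, and we set $\vartheta_n=\sum_{j\ge n}\varphi^{(j)}$. By charge conservation we can write:
\begin{equation}
\gamma^{n\Delta_q}F^{(n)}=c_n+P_n+Q_n\;,
\end{equation}
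where $c_n$ is a constant, $P_n$ has degree $2\Delta_q$, and $Q_n$ contains the degrees $2\Delta_q+2$ and higher. Let $Z_n$ be the coefficient of $\psi^\pm$, or of $\psi^+\psi^-$, obtained by evaluating $P_n$ on constant fields.

\begin{proposition}\label{prp:obs}
The limit $Z(O)=\lim_nZ_n$ exists. With $N_O=e^{-\kappa x_2/L}$, we have:
\begin{equation}\label{eq:obs}
|c_n|+\|P_n\|_{\bm a_n}\le C_\gamma N_O\;,\qquad\|Q_n\|_{\bm a_n}+|Z_n-e^{iq\vartheta_n}Z(O)|\le C_\gamma N_O\gamma^{-n/2}\;.
\end{equation}
The functional $Z$ has the properties stated in Theorem \ref{thm:corr}, and $Z(O)$ is continuous under termwise convergence of $\Phi$.
\end{proposition}

\begin{proof}
Let $\mathsf p_n=\|P_n\|_{\bm a_n}$, $\mathsf q_n=\|Q_n\|_{\bm a_n}$ and $e_n=C_\gamma\delta_n(\mathsf p_n+\mathsf q_n)$. By Lemma \ref{lem:tree}(ii), up to a constant and to an error of norm $e_n$:
\[
P_{n+1}+Q_{n+1}=\gamma^{\Delta_q}\cS P_n+\gamma^{\Delta_q}\cS\EE_\Gamma Q_n\;.
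\]
In the last term, the part of degree $2\Delta_q$ has norm at most $C\mathsf q_n$, and the higher part has norm at most $C\mathsf q_n/\gamma$. In the first term we move all the fields of $P_n$ to $\hat{\bm a}_n$. By \eqref{eq:M2} this costs $C\mathsf p_n/\gamma$, and by \eqref{eq:M1} what remains has norm at most $C|Z_n|$. To compute $Z_{n+1}$ we use instead the last claim of Lemma \ref{lem:M}, and $|\varphi_x-\varphi_y|\le C\delta_n|x-y|$. We obtain:
\begin{equation}\label{eq:rec}
\begin{split}
\mathsf q_{n+1}&\le C\gamma^{-1}\mathsf q_n+e_n\;,\\
|Z_{n+1}-e^{-iq\varphi^{(n)}}Z_n|&\le C\mathsf q_n+e_n\;,\\
\mathsf p_{n+1}&\le C|Z_n|+C\gamma^{-1}\mathsf p_n+C\mathsf q_n+e_n\;,
\end{split}
\end{equation}
with $C$ depending only on $\kappa$.

Let $\mathsf m_n=\max_{j\le n}(\mathsf p_j+\mathsf q_j)$. By \eqref{eq:flow}, the first line gives $\mathsf q_j\le(\mathsf q_0+C_\gamma\lambda\mathsf m_n)\gamma^{-j/2}$ for $j\le n+1$. Inserting this in the second line, and then in the third, we get $\mathsf m_{n+1}\le C\mathsf m_0+C_\gamma\lambda\mathsf m_n$. For $\lambda$ small it follows that $\mathsf m_n\le C\mathsf m_0$, and $\mathsf m_0\le CN_O$ by \eqref{eq:scale0}. The right-hand side of the second line is thus at most $C_\gamma(\mathsf q_0+\lambda N_O)\gamma^{-n/2}$. This proves the existence of $Z(O)$ and the bounds on $P_n$, $Q_n$, $Z_n$. The bound on $c_n$ follows from $\langle F^{(n)}\rangle_n=0$.

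Each $Z_n$ is linear in $O$ and independent of $x_0$, and $\Theta$ gives $Z(O^*)=\overline{Z(O)}$. Continuity follows from Section \ref{sec:iter}, since the convergence of $Z_n$ is uniform in $\Phi$. For $O=a_{\vec x,\sigma}$, Proposition \ref{prp:bulk} and Lemma \ref{lem:tree}(ii) give $\mathsf q_0\le C\lambda$ and $|Z_0|=|\xi_\sigma(k_F;x_2)|/\sqrt{v_0}+O(\lambda)$. The second line of \eqref{eq:rec} then proves the last bound in \eqref{eq:TZ}.
\end{proof}

At this point $\gamma$ is fixed, and we stop tracking the dependence of the constants on it.

\subsubsection{Comparison with the free chiral fermion}

Let $g^{(n)}$ be the kernel of $\varrho g^{s^{(n)}}$, and let $\PP_n$ be the corresponding Gaussian integral.

\begin{lemma}\label{lem:gauss}
For an observable on scale $n$, with $\diam$ the Euclidean diameter:
\[
|\langle F\rangle_n-\PP_n(F)|\le C\gamma^{-n/2}(1+\diam A)\|F\|_A\;.
\]
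\end{lemma}

\begin{proof}
By \eqref{eq:Gamma}, $\PP_{n+1}(\cS\EE_\Gamma F)=\PP_{\varrho g^K}(F)$. By Lemma \ref{lem:tree}(ii), this differs from $\PP_{n+1}(\fR_nF)$ by at most $C\delta_n\|F^\circ\|$. Next, interpolate linearly between $\varrho g$ and $\varrho g^K$. The derivative of the integral of a monomial of degree $m$ is a sum of at most $m^2$ terms. Each is an entry of $\varrho(g^K-g)$, bounded by \eqref{eq:gKg}, times a minor, bounded by $b^{m-2}$. Therefore:
\[
|\PP_{n+1}(\fR_nF)-\PP_n(F)|\le C\delta_n(1+\diam A)\|F^\circ\|_A\;.
\]
We sum this over the scales $j\ge n$. By Proposition \ref{prp:step}(iii) the non-constant part of $\fR_j\cdots\fR_nF$ decreases to zero, so its Gaussian integral converges to $\langle F\rangle_n$.
\end{proof}

We now define the travel time. Let $t^{(j)}_x=\partial(\tilde s_x-s_x)(0)$ be the correction produced by the $j$-th step. It is real by \eqref{eq:factsym}, and $|t_x^{(j)}|\le C\lambda\gamma^{-j/2}$. Set:
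\begin{equation}
T(x_1)=\int_0^{x_1/L}dy\,\Big(1+\sum_{j\ge0}t^{(j)}_{\lceil y/\gamma^j\rceil}\Big)\;.
\end{equation}
Since $v_0=L$, the first of \eqref{eq:TZ} holds. For a point on scale $n$, let $z^{(n)}(\bm x)=x_0-i\gamma^{-n}T(L\gamma^nx_1)$.

\begin{lemma}\label{lem:gn}
For $|\bm x-\bm y|\ge1$:
\[
\Big|g^{(n)}(\bm x,\bm y)-\frac1{2\pi\big(z^{(n)}(\bm x)-z^{(n)}(\bm y)\big)}\Big|\le\frac C{|\bm x-\bm y|^2}+C\gamma^{-n/2}|\bm x-\bm y|\;.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:snew} and induction, $\partial s^{(n)}_x(0)$ is the mean of $1+\sum_{j<n}t^{(j)}_{\lceil y/\gamma^j\rceil}$ over $\gamma^n(x-1)<y\le\gamma^nx$. Suppose that $x_1>y_1$, and let $\tau=\gamma^{-n}(T(L\gamma^nx_1)-T(L\gamma^ny_1))$. By \eqref{eq:flow}, for $|\omega|\le2$:
\[
\sum_{y_1<x\le x_1}s^{(n)}_x(\omega)=\omega\tau+O\big(\gamma^{-n/2}|x_1-y_1|\big)\;.
\]
Up to the second error term, $g^{(n)}$ is then $\frac i{2\pi}\int_0^\infty d\omega\,\varrho(\omega)e^{-\omega w}$, with $w=\tau+i(x_0-y_0)$. Two integrations by parts give $\frac i{2\pi w}+O(|w|^{-2})$, which is the claim. The case $x_1<y_1$ is the same, with negative frequencies. The case $x_1=y_1$ is the average of the two.
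\end{proof}

\subsubsection{Proof of Theorem \ref{thm:corr}}

It remains to prove \eqref{eq:apriori} and \eqref{eq:main}. We can assume that $R_*$ is large, since $|S_m|\le2^m$. We can also assume that $\sum_iq_i=0$, since otherwise both correlations vanish; then $\Delta$ is a positive integer. We add an index $i$ to the objects associated with $O_i$, and we set $N=\prod_iN_{O_i}$. By \eqref{eq:rep} and \eqref{eq:scale0}:
\begin{equation}\label{eq:pf1}
S_m=\Big\langle\prod_iF_i^{(0)}\Big\rangle_0+O\big(e^{-c\sqrt{R_*}}\big)\;.
\end{equation}
Together with \eqref{eq:obs}, this proves \eqref{eq:apriori}, and also \eqref{eq:main} for bounded $R$.

For $R$ large, choose $n$ such that $D:=R\gamma^{-n}$ lies between $R^{1/(2\Delta+5)}$ and $\gamma R^{1/(2\Delta+5)}$. On scale $n$ the mutual distances of the anchors are of order $D$, and:
\begin{equation}\label{eq:D}
\gamma^{-n/2}D\le CD^{-\Delta-1}\le CD^{-2}\;.
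\end{equation}
We apply \eqref{eq:factor} $m-1$ times on each scale $j<n$. The errors add up to at most $CN\sum_{j<n}e^{-c\sqrt{R\gamma^{-j}}}\le CNe^{-c\sqrt D}$. Hence:
\begin{equation}\label{eq:pf2}
\Big\langle\prod_iF_i^{(0)}\Big\rangle_0=\gamma^{-n\Delta}\Big\langle\prod_i(c_{i,n}+P_{i,n}+Q_{i,n})\Big\rangle_n+O\big(Ne^{-c\sqrt D}\big)\;.
\end{equation}
From $\langle F_i^{(n)}\rangle_n=0$, Lemma \ref{lem:gauss} and \eqref{eq:obs}, we have $c_{i,n}=-\PP_n(P_{i,n})+O(N_{O_i}\gamma^{-n/2})$. Using Lemma \ref{lem:gauss} again, and \eqref{eq:D}, the expectation on the right of \eqref{eq:pf2} is:
\begin{equation}\label{eq:pf3}
\PP_n\Big(\prod_i\big(P_{i,n}-\PP_n(P_{i,n})\big)\Big)+O\big(ND^{-\Delta-1}\big)\;.
\end{equation}
The main term is a sum over pairings without self-contractions, each with $\Delta$ propagators. Consider a propagator that joins a field of $P_{i,n}$ at $\bm y$ to a field of $P_{j,n}$ at $\bm y'$. Let $\mathsf d=1+|\bm y-\bm a_{i,n}|+|\bm y'-\bm a_{j,n}|$. Then:
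\[
\Big|g^{(n)}(\bm y,\bm y')-\frac{\gamma^n}{2\pi(z_i-z_j)}\Big|\le C\frac{\mathsf d^2}{D^2}\;.
\]
For $\mathsf d\le cD$ this follows from Lemma \ref{lem:gn} and \eqref{eq:D}, and for $\mathsf d>cD$ from the boundedness of $g^{(n)}$. Powers of $\mathsf d$ are absorbed by the weights in $\|P_{i,n}\|_{\bm a_{i,n}}$. Therefore \eqref{eq:pf3} equals:
\begin{equation}\label{eq:pf4}
\gamma^{n\Delta}\prod_iZ_{i,n}\,\Big\langle\prod_i\Psi_{q_i}(z_i)\Big\rangle_{\rm ch}+O\big(ND^{-\Delta-1}\big)\;.
\end{equation}
Finally, $|\vartheta_{i,n}-\vartheta_{j,n}|\le C\sum_{l\ge n}\delta_lD\le C\gamma^{-n/2}D$. A phase common to all the operators drops out, because $\sum_iq_i=0$. By \eqref{eq:obs} and \eqref{eq:D}, we can thus replace $Z_{i,n}$ by $Z(O_i)$ in \eqref{eq:pf4}. The total error in \eqref{eq:pf2} is at most $CN\gamma^{-n\Delta}D^{-\Delta-1}=CNR^{-\Delta}/D$. With \eqref{eq:pf1}, this proves \eqref{eq:main}. \qed

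\section{Transport coefficients}\label{sec:transport}

This section uses only Theorem \ref{thm:corr}, and the continuity of $Z$ in $\Phi$. For operators $O,O'$ of charge zero and bounded norm and radius, located at $\vec x,\vec y$, Eqs.~\eqref{eq:TZ}--\eqref{eq:main} give:
\begin{equation}\label{eq:decay}
|\langle\TO\,O(t);O'\rangle|\le\frac{Ce^{-c(x_2+y_2)}}{1+t^2+|x_1-y_1|^2}+Ce^{-c\sqrt{|t|+|\vec x-\vec y|}}\;,
\end{equation}
where the semicolon denotes truncation.

\subsection{Response functions in imaginary times}

The dynamics with the perturbation restricted to $X$ converges in norm on local operators as $X\uparrow\Lambda$. Hence $\langle\cdot\rangle$ is a ground state \cite[Proposition 5.3.25]{BR}. Let $\Omega$ be its GNS vector and $\cH_\Omega\ge0$ the GNS Hamiltonian. The functions $t\mapsto\langle O(t)O'\rangle_{\beta,X}$ are analytic and bounded by $\|O\|\|O'\|$ in the strip $0<\operatorname{Re}t<\beta$, and they converge on the imaginary axis. Their limit for $t>0$ is therefore $\langle\Omega,Oe^{-t\cH_\Omega}O'\Omega\rangle$.

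We may subtract from $\mathcal P$ its expectation without changing \eqref{eq:kubo}. The spectral theorem then gives:
\begin{equation}\label{eq:wick}
\begin{split}
\chi_\nu(\eta,\theta,\ell)&=\langle\Omega,\mathcal P(\cH_\Omega+i\eta)^{-1}\mathcal J_\nu\Omega\rangle+\langle\Omega,\mathcal J_\nu(\cH_\Omega-i\eta)^{-1}\mathcal P\Omega\rangle\\
&=\int_\RR dt\,e^{-i\eta t}\langle\TO\,\mathcal P(t);\mathcal J_\nu\rangle\;.
\end{split}
\end{equation}
The integral converges absolutely by \eqref{eq:decay}. In particular, the limit $\eta\to0^+$ exists.

\subsection{Current-current Ward identity}

\begin{lemma}\label{lem:sum}
For every local operator $O$ of charge zero and every $t\ne0$, we have $\sum_{\vec x}\langle\TO\,n_{\vec x}(t);O\rangle=0$.
\end{lemma}

\begin{proof}
Let $f(\vec x)=\varrho(x_1/R)\varrho(x_2/R)$, with $R$ large. By \eqref{eq:cont}, $[\cH,n(f)]$ is a sum of operators of norm at most $C/R$, located at distance of order $R$ from the origin. By \eqref{eq:decay}, for $t\neq0$:
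\[
\big|\partial_t\langle\TO\,n(f)(t);O\rangle\big|\le\frac C{R^2+t^2}+CRe^{-c\sqrt{R+|t|}}\;.
\]
We integrate from $t$ to $\sgn(t)\cdot\infty$, where the correlation vanishes, and we let $R\to\infty$.
\end{proof}

\subsection{Vertex Ward identity}

Define the uniformly bounded step functions:
\[
\mathfrak z_{\nu,\theta}(x)=\sum_{x_2\ge0}Z\big(j_{\nu,(\lfloor x/\theta\rfloor,x_2)}\big)\;,\qquad x\in\RR\;.
\]

\begin{lemma}\label{lem:vertex}
As $\theta\to0$, $\mathfrak z_{\nu,\theta}-w_{\nu,\theta}\to0$ weak-$*$ in $L^\infty(\RR)$, for $\nu=0,1$.
\end{lemma}

\begin{proof}
Every sequence $\theta\to0$ has a subsequence along which $T_\theta\to\mathcal T$ locally uniformly and $\mathfrak z_{\nu,\theta}\to\mathfrak z_\nu$ weak-$*$. The function $\mathcal T$ is increasing and bi-Lipschitz. We have to show that $\mathfrak z_0=\mathcal T'$ and $\mathfrak z_1=1$.

Take $\bm y,\bm y'\in\RR^2$ with $y_0\ne y_0'$. Let $f\in C_c^\infty(\RR^2)$ be constant near $\bm y$ and zero near $\bm y'$. Fix $\sigma$ and $y_2$ with $\xi_\sigma(k_F;y_2)\neq0$, and let:
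\[
\mathcal A=a_{(\lfloor y_1/\theta\rfloor,y_2),\sigma}(y_0/\theta)\;a^*_{(\lfloor y'_1/\theta\rfloor,y_2),\sigma}(y'_0/\theta)\;.
\]
By \eqref{eq:TZ}, the amplitudes of these two operators are bounded away from zero, if $\lambda_0$ is small enough. Let $f_t(\vec x)=f(\theta t,\theta x_1)\varrho(\theta x_2)$. The function $t\mapsto\langle\TO\,n(f_t)(t);\mathcal A\rangle$ has compact support. For small $\theta$ its only jump is at $t=y_0/\theta$, and it equals $-f(\bm y)\langle\TO\mathcal A\rangle$, since $[n_{\vec x},a_{\vec x,\sigma}]=-a_{\vec x,\sigma}$. Hence:
\begin{equation}\label{eq:WI}
\int dt\,\big\langle\TO\,\big(n(\partial_tf_t)+[\cH,n(f_t)]\big)(t);\mathcal A\big\rangle=f(\bm y)\langle\TO\mathcal A\rangle\;.
\end{equation}
This holds for large finite $\beta$ and $X$, and passes to the limit by bounded convergence.

The terms of \eqref{eq:WI} located at $x_2\ge1/(2\theta)$ contribute $O(e^{-c/\sqrt\theta})$, by \eqref{eq:apriori}. By \eqref{eq:cont}, the other terms are:
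\[
\theta\big(\partial_0f\,n_{\vec x}-i\partial_1f\,j_{1,\vec x}\big)+O(\theta^2)\;,
\]
with the derivatives evaluated at $(\theta t,\theta x_1)$. They vanish unless $(t,x_1)$ is at distance of order $1/\theta$ from both factors of $\mathcal A$. We can therefore apply \eqref{eq:main} to both sides of \eqref{eq:WI}, and use:
\[
\langle\Psi_0(z)\psi^-(w)\psi^+(w')\rangle_{\rm ch}=\frac{\langle\psi^-(w)\psi^+(w')\rangle_{\rm ch}}{2\pi}\Big(\frac1{z-w'}-\frac1{z-w}\Big)\;.
\]
We divide by $\langle\TO\mathcal A\rangle$, whose modulus is of order $\theta$. We let $\theta\to0$, and then $y_0'\to\infty$. With $z(\bm x)=x_0-i\mathcal T(x_1)$, the result is:
\begin{equation}\label{eq:WIlim}
\int d\bm x\,\frac{\mathfrak z_0(x_1)\partial_0f(\bm x)-i\mathfrak z_1(x_1)\partial_1f(\bm x)}{z(\bm x)-z(\bm y)}=-2\pi f(\bm y)\;.
\end{equation}

First take $f=f^{0}(x_0)f^{1}(x_1)$, with $0\ne f^0\ge0$ supported in $x_0>y_0$. The function $k(x_1)=\int dx_0\,f^0(x_0)/(z(\bm x)-z(\bm y))$ is Lipschitz and has positive real part. By \eqref{eq:WIlim}, $\mathfrak z_1k$ has a bounded distributional derivative. So $\mathfrak z_1$ is locally Lipschitz. We can now integrate by parts in \eqref{eq:WIlim}, for $f$ vanishing near $\bm y$, and we find:
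\[
\mathfrak z_1\mathcal T'-\mathfrak z_0=i\,\mathfrak z_1'\cdot\big(z(\bm x)-z(\bm y)\big)\qquad\text{for almost every }\bm x\;.
\]
The left-hand side does not depend on $x_0$. Hence $\mathfrak z_1$ is constant and $\mathfrak z_0=\mathfrak z_1\mathcal T'$. Finally, we change variable to $t=\mathcal T(x_1)$ and use $(\partial_0-i\partial_t)(x_0-it)^{-1}=2\pi\delta$. The left-hand side of \eqref{eq:WIlim} becomes $-2\pi\mathfrak z_1f(\bm y)$, so that $\mathfrak z_1=1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:resp}}

\paragraph{The response functions.} Let $\mathcal C(u)=\theta^{-1}\langle\TO\,\mathcal P(u/\theta);\mathcal J_\nu\rangle$. By \eqref{eq:wick}, $\chi_\nu=\int du\,e^{-iu\eta/\theta}\mathcal C(u)$. We claim that, for $u\ne0$:
\begin{equation}\label{eq:dom}
|\mathcal C(u)|\le C\log(1+u^{-2})+C\ell e^{-c\sqrt{|u|/\theta}}\;.
\end{equation}
For $|u|\ge1$, this follows by summing \eqref{eq:decay} over $\vec x$ and $\vec y$. For $|u|\le1$, we first use Lemma \ref{lem:sum} to write:
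\[
\mathcal C(u)=\sum_{\vec x,\vec y}\phi(\theta y_1,y_2/\ell)\big(\mu(\theta\vec x)-\mu(\theta\vec y)\big)\langle\TO\,n_{\vec x}(u/\theta);j_{\nu,\vec y}\rangle\;.
\]
The difference is bounded by $C\min(1,\theta|\vec x-\vec y|)$, and $y_1$ takes $O(1/\theta)$ values. The second term in \eqref{eq:decay} gives the second term in \eqref{eq:dom}. The first term gives at most:
\[
\frac C\theta\sum_{x\in\ZZ}\frac{\min\big(1,\theta(1+|x|)\big)}{1+(u/\theta)^2+x^2}\le C\log(1+u^{-2})\;.
\]
This proves \eqref{eq:dom}. Its first term is integrable, and the integral of the second is $O(\theta\ell)$.

Take any sequence of parameters with $\ell\to\infty$ and $\theta\ell\to0$. Pass to a subsequence such that $T_\theta\to\mathcal T$ and $\eta/\theta\to\eta_*\in[0,\infty]$, and set $w_0=\mathcal T'$, $w_1=1$. For fixed $u\ne0$ we apply \eqref{eq:main}, with $R$ of order $1/\theta$. The exponential decay of $Z$ allows us to evaluate the test functions at depth zero. By Lemma \ref{lem:vertex}:
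\begin{equation}
\mathcal C(u)\to\mathcal C_\infty(u):=\frac1{4\pi^2}\int dx\,dy\,\frac{\mathcal T'(x)\mu(x,0)\,w_\nu(y)\phi(y,0)}{\big(u-i(\mathcal T(x)-\mathcal T(y))\big)^2}\;.
\end{equation}
By \eqref{eq:dom}, the convergence holds in $L^1(\RR)$.

To compute the Fourier transform of $\mathcal C_\infty$, let $\mathfrak m(t)=\mu(\mathcal T^{-1}(t),0)$. This function is Lipschitz with compact support, so $\hat{\mathfrak m}(p)=\int dt\,e^{ipt}\mathfrak m(t)$ is integrable. Using $(u-it)^{-2}=\int_{pu>0}dp\,|p|e^{-|pu|+ipt}$, we get for $\eta_*<\infty$:
\[
\begin{split}
\int du\,e^{-i\eta_*u}\int dt\,\frac{\mathfrak m(t)}{4\pi^2(u-i(t-t'))^2}
&=\int\frac{dp}{4\pi^2}\,\frac{p}{p+i\eta_*}\,\hat{\mathfrak m}(p)e^{-ipt'}\\
&=\frac1{2\pi}\int_{-\infty}^{t'}dt\,\mathfrak m'(t)e^{-\eta_*(t'-t)}\;.
\end{split}
\]
Thus $\chi_\nu$ converges to the main term of \eqref{eq:resp}, with $\mathcal T,w_\nu,\eta_*$ in place of $T_\theta,w_{\nu,\theta},\eta/\theta$. The main term of \eqref{eq:resp} has the same limit, because its inner integral converges locally uniformly in $y$. If $\eta_*=\infty$, then $\chi_\nu\to0$ by the Riemann--Lebesgue lemma, while the main term is $O(\theta/\eta)$. Since the sequence was arbitrary, \eqref{eq:resp} holds uniformly in $\eta$. Letting $\eta\to0^+$:
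\begin{equation}\label{eq:static}
\chi_\nu(0^+,\theta,\ell)=\frac1{2\pi}\int dy\,w_{\nu,\theta}(y)\,\mu(y,0)\phi(y,0)+o(1)\;,
\end{equation}
which gives $G_1=1/(2\pi)$.

\paragraph{Homogenization.} By Lemma \ref{lem:vertex}, tested on the interval $[0,1]$:
\begin{equation}\label{eq:birk}
\frac{T(N)}N=\frac1N\sum_{0\le x_1<N}\ \sum_{x_2\ge0}Z(n_{\vec x})+o(1)\qquad\text{as }N\to\infty\;,
\end{equation}
and similarly as $N\to-\infty$. Our construction of $Z$ singles out the origin, but the numbers $Z(n_{\vec x})$ do not depend on this choice. Indeed, for any $a=a_{\vec y,\sigma}$ with $Z(a)\ne0$, Eq.~\eqref{eq:main} gives:
\[
Z(n_{\vec x})=\lim_{t\to\infty}\pi t\,\frac{\langle\TO\,n_{\vec x}(0);a(t)a^*(-t)\rangle}{\langle\TO\,a(t)a^*(-t)\rangle}\;.
\]
Hence $\sum_{x_2}Z(n_{\vec x})$ is a bounded, continuous and translation covariant function of $\Phi$. In the ergodic case, Birkhoff's theorem shows that \eqref{eq:birk} converges almost surely to its expectation, which we call $1/v$. In the quasi-periodic case the convergence holds for every phase, because a rotation of the torus is uniquely ergodic on the closure of each orbit. By \eqref{eq:TZ}, $v=v_0+O(\lambda)$. Finally, $w_{0,\theta}\to1/v$ weak-$*$, and \eqref{eq:static} gives $G_0=1/(2\pi v)$. \qed

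\appendix

\section{Proof of Lemma \ref{lem:tree}}\label{app:tree}

In $\EE_\Gamma F$, each field of a monomial is either kept or integrated. A kept field has weight $b$ in the norm, and the integrated fields give a determinant bounded by $b$ per field. The exponential weights can only decrease when points are removed. This proves (i).

For the other items we use the Brydges--Battle--Federbush formula; see \cite{GeM,GMR}. It expresses the cumulant of $n\ge2$ monomials as a signed sum over the sets of $n-1$ contractions that connect the monomials into a tree. Each term is the product of the $n-1$ propagators, times the average, over a probability measure, of $\det[\langle p_{i(\bm x)},p_{i(\bm y)}\rangle\Gamma(\bm x,\bm y)]$. Here $\bm x,\bm y$ run over the remaining integrated fields, $i(\bm x)$ labels the monomial that contains $\bm x$, and the $p_i$ are unit vectors. Odd observables are included by multiplying them by auxiliary Grassmann generators.

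Fix a tree with coordination numbers $k_i$, and monomials of degrees $m_i$. At the vertex $i$, we choose the fields of the tree lines in $m_i!/(m_i-k_i)!$ ways. Every other field is either external or in the determinant. This gives the factor:
\[
\frac{m_i!}{(m_i-k_i)!}(2b)^{m_i-k_i}\le k_i!\,b^{-k_i}(3b)^{m_i}\;.
\]
We root the tree at the observable $F$, or at the vertex that contains the pinned external field. By the triangle inequality, the weight computed on \emph{all} the points of the graph is at most the product of the weights of the vertices and of $e^{d}$ over the tree lines. We integrate from the leaves towards the root. The sum over the cell of the outer end of a line gives a factor $\alpha$, and the vertex attached there is integrated with one point pinned in that cell.

By Cayley's formula there are $(n-2)!/\prod_i(k_i-1)!$ trees with given $k_i$. Moreover, $\sum_{\{k_i\}}\prod_ik_i=\binom{3n-3}{n-2}\le8^{n-1}$. Hence the norm of a cumulant with $n$ entries, at $h=b$, is at most:
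\begin{equation}\label{eq:cum}
(n-2)!\,(8\alpha b^{-2})^{n-1}\times\text{the product of the norms of the entries at }h=3b\;.
\end{equation}
Constants do not contribute to these cumulants. Summing over $n$ gives (ii).

For (iii), the product rule for cumulants gives:
\[
\cE(FF')-\cE F\,\cE F'=\sum_{n\ge0}\frac1{n!}\EE_\Gamma^{\rm T}(F;F';V;\dots;V)\;.
\]
Every tree contains a path from $F$ to $F'$, so the product of the weights is at least $e^{d(A,A')}$. We bound the pinned norm of $F'$ by its total norm, and we sum \eqref{eq:cum} with $n+2$ entries.

For (iv), we root each tree at a copy of $V$, measured in the norm $\|\cdot\|_{3b}$. The cumulant series for $\log\EE_\Gamma e^{tV}$ and for $\cE F$, with $tV$ in place of $V$ and with their constant terms, then converge in the Banach algebra with norm $\|\cdot\|_b$ for $|t|\le1$. The identity holds order by order in $t$, and hence at $t=1$. \qed

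\section{Proof of Proposition \ref{prp:bulk}}\label{app:bulk}

We start in the original units. By analytic perturbation theory, on a small complex disc around $k_F$ the spectrum of $\hat H(k)$ near $0$ consists of the simple eigenvalue $\varepsilon(k)$, and $\varepsilon$ is injective. We can choose $\xi(k)$ analytic, with spectral projection $\xi(k)\xi(\bar k)^*$. Let $k(\omega)$ solve $\varepsilon(k)=i\omega$; for real $\omega$ we have $\overline{k(\omega)}=k(-\omega)$.

By Assumption \ref{ass:2} and compactness, there are $c_0,c_1>0$ with the following property. For complex $|\omega|\le c_1$, the only singularity of $(\hat H(k)-i\omega)^{-1}$ in the strip $|\operatorname{Im}k|\le c_0$ is a simple pole at $k(\omega)$, and $|k(\omega)-k_F|\le c_0/2$.

Conjugating $\hat H(k)$ by $e^{tx_2}$ changes it by $O(|t|)$ in norm. By the Combes--Thomas argument, the resolvent on the lines $\operatorname{Im}k=\pm c_0$ has a kernel bounded by $Ce^{-c|x_2-y_2|}$. The same holds for the spectral projection, which is a contour integral of resolvents. Since this projection has rank one, $|\xi(k;x_2)|\le Ce^{-cx_2}$.

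In the formula
\[
G_\omega(\vec x,\vec y)=\int_0^{2\pi}\frac{dk}{2\pi}\,e^{ik(x_1-y_1)}(\hat H(k)-i\omega)^{-1}(x_2,y_2)
\]
we move the contour to $\operatorname{Im}k=c_0$ if $x_1>y_1$, and to $\operatorname{Im}k=-c_0$ otherwise. For small real $\omega$, the pole lies in the upper half-plane exactly when $\omega>0$. With $\Xi_\omega(\vec x)=e^{ik(\omega)x_1}\xi(k(\omega);x_2)/\sqrt{\varepsilon'(k(\omega))}$, we obtain:
\begin{equation}\label{eq:res}
G_\omega(\vec x,\vec y)=\frac i2\big(\sgn(x_1-y_1-\tfrac12)+\sgn\omega\big)\,\Xi_\omega(\vec x)\,\Xi_{-\omega}(\vec y)^*+Y^{\rm b}_\omega(\vec x,\vec y)\;,
\end{equation}
where $Y^{\rm b}$ is analytic in $|\omega|<c_1$ and bounded by $Ce^{-c|\vec x-\vec y|}$.

Now we change units so that $v_0=L$. Then \eqref{eq:res} holds for $|\omega|\le cL$. The function
\[
s^{(0)}_x(\omega)=s^{(0)}(\omega):=-iL\big(k(\omega)-k_F\big)=\omega+O(\omega^2/L)
\]
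is analytic there, and for $L$ large it has the required properties by Cauchy's estimates. Define:
\[
M^{\rm b}_\omega(\vec x,y)=\tilde\varrho(\omega)\,\mathbf 1\big(y=\lfloor x_1/L\rfloor\big)\,\Xi_\omega(\vec x)\,e^{ys^{(0)}(\omega)}\;.
\]
The exponential factors combine into $e^{ik_FLy}e^{ik(\omega)(x_1-Ly)}$, which is bounded. Thus the claims on $M^{\rm b}$ follow from \eqref{eq:gevrey}, for $\kappa$ small.

For $|\omega|\le2$, the symbol $M^{\rm b}_\omega g^{s^{(0)}}_\omega(M^{\rm b}_{-\omega})^*$ is the first term in \eqref{eq:res}, with $\sgn(x_1-y_1-\frac12)$ replaced by $\sgn(\lfloor x_1/L\rfloor-\lfloor y_1/L\rfloor)$. The two signs differ only if $x_1,y_1$ lie in the same block. So $\Gamma^{\rm b}$ is the sum of $(1-\varrho)G$ and of $\varrho$ times an analytic, exponentially decaying symbol. The latter satisfies \eqref{eq:bulkbd} by \eqref{eq:gevrey}.

For $|\omega|\ge1$, the Combes--Thomas bound and Cauchy's estimates give:
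\[
|\partial^k_\omega G_\omega(\vec x,\vec y)|\le k!\,(C/|\omega|)^{k+1}e^{-c|\vec x-\vec y|}\;.
\]
For $|x_0-y_0|\ge1$ we repeat the proof of the second of \eqref{eq:gevrey}, keeping only the derivatives of order $k\ge1$, which are integrable. For $|x_0-y_0|\le1$ we write $G_\omega=i/\omega-(i/\omega)HG_\omega$. The second term is integrable on $|\omega|\ge1$. The first is diagonal in space, and $(1-\varrho)/\omega$ has a bounded Fourier transform. This proves \eqref{eq:bulkbd} for $\beta=\infty$, and for $\beta\ge1$ by antiperiodization.

Finally, the free covariance $G$ of any self-adjoint one-particle Hamiltonian has determinant bound $2$, for every $\beta$. This is the bound of Pedra and Salmhofer \cite{PS}, in the form given in the appendix of \cite{DRS}. It extends from finite lattices to $\Lambda$, and to $\beta=\infty$, by pointwise convergence of the kernels. The second term in \eqref{eq:Gdec} has a finite determinant bound by Lemma \ref{lem:gram}, and therefore so does $\Gamma^{\rm b}$. \qed

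\end{document}
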